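\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\cube}[1]{\{\pm1\}^{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Prog}{\mathcal{S}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\AC}{\mathbf{AC^0}}
\newcommand{\TV}{{\sf TV}}
\newcommand{\sign}{{\sf sign}}
\newcommand{\law}{{\sf law}}
\newcommand{\dis}{{\sf dis}}
\newcommand{\Gseq}{\Gamma^{\sf seq}}
\newcommand{\Gpar}{\Gamma^{\sf par}}
\newcommand{\Gproj}{\Gamma^{\sf proj}}
\newcommand{\Ex}{\mathop{{\bf E}\/}}
\renewcommand{\Pr}{\mathop{\bf Pr\/}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}[corollary]{Proposition}
\newtheorem{definition}[corollary]{Definition}
\newtheorem{claim}[corollary]{Claim}
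\newtheorem{problem}[corollary]{Problem}

\begin{document}

\title{A Lifting Theorem for Sampling \\ and an Exponential Depth Hierarchy for Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We turn average-case lower bounds for computing a function into lower bounds for sampling a
distribution. For a Boolean function $f$ on $k$ bits, let $\D_f$ consist of a uniform string $x$ of
length ${\rm poly}(k)$, followed by the values of $f$ on all $k$-term arithmetic progressions of
coordinates of $x$. We prove that if a noise-stable map samples $\D_f$, even very roughly, then
substituting constants and literals into one of its output bits gives a function that agrees with
$f$ on a $1-O(1/k)$ fraction of the inputs. For small-depth circuits this reduction loses nothing in
size or in depth.

\medskip

As a consequence we obtain an exponential depth hierarchy for sampling. For every $d$ there is an
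explicit distribution on $N$ bits that polynomial-size circuits of depth $d+1$ sample exactly, and
that is at statistical distance $1-\exp(-N^{\Omega(1/d)})$ from the output of every depth-$d$ circuit
of size $\exp(N^{O(1/d)})$, for a small enough constant in the exponent. We also exhibit a
distribution that is sampled by polynomial-size DNFs and requires decision trees of depth
$N^{\Omega(1)}$.

\medskip

These distributions have samplers of polylogarithmic sensitivity, so their hardness is invisible to
the sensitivity method whose limits were pointed out by Benjamini, Cohen and Shinkar. Our proof
inverts the sampler on a few coordinates, using optimal transport in Gaussian space.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

A circuit can be asked to compute a function, or to generate a distribution from random bits, and the
second task can be far easier than the first. The standard example is parity. It has no small circuits
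of constant depth~\cite{Has86}, yet a uniform string followed by its parity can be generated so that
each output bit reads two input bits. The sampler chooses its own representation of the string, and in
that representation the parity is easy to read off.

Lower bounds for sampling have therefore needed arguments of their own. Lovett and Viola~\cite{LV12}
built one on the fact that functions in $\AC$ have low average sensitivity~\cite{LMN93,Bop97}.
Benjamini, Cohen and Shinkar~\cite{BCS16} showed that this approach gives nothing for the Hamming
ball, which is a bi-Lipschitz image of the cube, and concluded that the subject needs ideas that go
beyond sensitivity. For computation, much finer lower bounds have long been available. For instance,
removing a single layer from a circuit can force its size to become
exponential~\cite{Has86,RST15,HRST17}. This raises the following question.

\begin{problem}\label{prob:main}
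Can a lower bound for computing a function $f$ be transferred to a lower bound for sampling some
distribution that is no harder than $f$? In particular, is there a distribution that has
polynomial-size samplers of depth $d+1$ and requires exponential size in depth $d$?
\end{problem}

\noindent
The obvious candidate $(z,f(z))$ fails, as parity shows, and taking independent copies does not help.
Sensitivity does not answer the question either. A polynomial-size circuit of depth $d+1$ has
polylogarithmic average sensitivity, and that much is attained by DNFs of quasi-polynomial size. So
comparing sensitivities cannot give more than a quasi-polynomial gap. To our knowledge, no larger gap
between two constant depths was known for sampling.

\subsection{Our Results}

We answer Problem~\ref{prob:main} positively for samplers that are stable under noise, a class that
includes small-depth circuits. Bits take the values $\pm1$, and $\TV$ denotes statistical distance.
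For a prime $n>k$, let $\Prog$ be the family of the $n(n-1)$ progressions
\[
S=(i+\ell,\ i+2\ell,\ \dots,\ i+k\ell),\qquad i,\ell\in\Z_n,\quad \ell\neq0 .
\]
For $f\colon\cube{k}\to\cube{}$, let $\D_{f,n}$ be the distribution of the $n^2$ bits
\[
\bigl(x,\ (f(x_S))_{S\in\Prog}\bigr),\qquad x\sim\cube{\Z_n}.
\]
It can be sampled exactly by evaluating $f$ on each progression. We show that a stable sampler has
essentially no better option. A \emph{projection} is a map $\pi\colon\cube{k}\to\cube{r}$ each of
whose output bits is a constant, an input bit, or a negated input bit.

\begin{definition}\label{def:stable}
A function $g\colon\cube{r}\to\cube{}$ is \emph{$(K,\alpha)$-stable} if the following holds for every
$\rho\le K^{-10}$ and every distribution $\mu$ on $\cube{r}$ with $\max_s\mu(s)\le 2^{-r}/\alpha$. If
$s\sim\mu$, and $s'$ is obtained by flipping each bit of $s$ independently with probability $\rho$,
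then $\Pr[g(s)\ne g(s')]\le K^{-3}$.
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
Let $K$ be a sufficiently large integer. Let $2\le k\le K$, $r\le e^K$ and $\alpha\ge e^{-K}$, and let
$n\ge K^{2400}$ be prime. Let $f\colon\cube{k}\to\cube{}$, and let $F\colon\cube{r}\to\cube{n^2}$ be
a map whose output bits are $(K,\alpha)$-stable. Suppose that for a uniform seed $U$,
\[
\TV(F(U),\D_{f,n})\le1-\alpha .
\]
Then there are an output bit $g$ of $F$ and a projection $\pi$ such that
\[
\Pr_{z\sim\cube{k}}[\,g(\pi(z))\neq f(z)\,]\le 20/K .
\]
\end{theorem}

\noindent
We have not tried to optimize the exponent $2400$. The stability hypothesis holds in many models. The
size of a circuit is its number of wires, gates have unbounded fan-in, and negations are at the inputs.

\begin{proposition}\label{prop:stable}
Fix $d\ge1$ and let $K$ be sufficiently large. A function $g$ is $(K,\alpha)$-stable in each of the
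following cases.
\begin{enumerate}
\item It has an AND/OR circuit of depth $d$ and size at most $2^{K^{1/d}}$, and $\alpha\ge2^{-K^{1/d}}$.
\item It has a decision tree of depth at most $K$, and $\alpha>0$.
\item It has total influence at most $K^6$, or is a function of at most $\sqrt K$ halfspaces, and
$\alpha\ge1/K$.
\end{enumerate}
\end{proposition}

\noindent
Write $\D_f=\D_{f,n}$, where $n$ is the least prime that is at least $k^{2400}$.

\begin{corollary}[Sampling is as hard as computing]\label{cor:circuits}
Fix $d\ge1$, let $k$ be sufficiently large, and let $m\le2^{k^{1/d}}$. Suppose that each output bit of
$F$ has a circuit of depth $d$ and size $m$, and that $\TV(F(U),\D_f)\le1-2^{-k^{1/d}}$. Then some
circuit of depth $d$ and size at most $m$ agrees with $f$ on a $1-20/k$ fraction of the inputs.
\end{corollary}

\noindent
Indeed, after discarding the seed bits that are never read, at most $n^2m\le e^k$ remain. Apply
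Theorem~\ref{thm:main} with $K=k$, and note that a projection increases neither size nor depth.

\paragraph{A depth hierarchy.}
Corollary~\ref{cor:circuits} applies to every function, including functions that are themselves in
$\AC$. This gives the second part of Problem~\ref{prob:main}.

\begin{corollary}[Depth hierarchy for sampling]\label{cor:hierarchy}
There is an absolute constant $c>0$ such that for every $d\ge1$ and infinitely many $N$ there is an
explicit distribution on $\cube{N}$ with the following properties.
\begin{enumerate}
\item It is sampled exactly by a map whose output bits are read-once formulas of depth at most $d+1$.
\item It is at statistical distance at least $1-2^{-N^{c/d}}$ from the output of every circuit of
depth $d$ and size $2^{N^{c/d}}$, on any number of random bits.
\end{enumerate}
\end{corollary}

\paragraph{Decision trees and data structures.}
In the cell-probe model each output bit is a decision tree. Already DNFs are exponentially stronger
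than this model as samplers.

\begin{corollary}\label{cor:trees}
There is an absolute constant $c>0$ such that for infinitely many $N$ there is an explicit
distribution on $\cube{N}$ that is sampled exactly by read-once DNFs, and is at statistical distance
at least $1-e^{-N^c}$ from the output of every map whose output bits are decision trees of depth $N^c$.
\end{corollary}

\noindent
By an observation of Viola~\cite{Vio12}, these results also apply to succinct data structures.
Suppose that $x$ can be encoded in $n+R$ bits from which all the bits $x_j$ and $f(x_S)$ can be
recovered. Running the recovery procedure on a uniform string gives a sampler at distance at most
$1-2^{-R}$ from $\D_f$. So by Corollary~\ref{cor:circuits}, for $R\le k^{1/d}$ no encoding allows
depth-$d$ circuits to answer the queries more cheaply than by approximating $f$ on a raw input.

\subsection{The Complexity of Distributions}\label{sec:related}

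The systematic study of sampling lower bounds was initiated by Viola~\cite{Vio12}. Lovett and
Viola~\cite{LV12} proved that $\AC$ cannot sample good codes, and Beck, Impagliazzo and
Lovett~\cite{BIL12} made the distance exponentially close to $1$. A second method is based on
extractors~\cite{Vio14}. It yields hard input-output pairs~\cite{Vio20}, and has recently been extended
to several models at once by Byramji, Kane, Morris and Ostuni~\cite{BKMO26}. In these exponential lower
bounds the target is hard for every constant depth, so they do not distinguish one depth from another.
For recent work on local samplers and on polynomial samplers see~\cite{KOW24,KS26,Zho26}.

The closest predecessor of Corollary~\ref{cor:hierarchy} is in~\cite{LV12}. There it is shown that,
for a suitable design, Nisan's generator against depth $d$ cannot be sampled by small circuits of
smaller depth. That generator applies parity to the sets of a design, and the proof is by sensitivity.
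Our distribution has the same Nisan--Wigderson shape~\cite{NW94}, with an arbitrary function in place of
parity. The closest predecessors of Corollary~\ref{cor:trees} are Viola's separation of $\AC$ from
low-depth decision trees~\cite{Vio23}, and the cell-probe lower bound for permutations of Alekseev,
G\"o\"os, Myasnikov, Riazanov and Sokolov~\cite{AGMRS25}. The lower bounds in both are at most
polylogarithmic.

Two known ideas enter our proof. One is to remove global correlations by conditioning on a small random
sample, as in the pinning lemma of Montanari~\cite{Mon08} and the correlation rounding of Raghavendra
and Tan~\cite{RT12}. Viola's separator~\cite{Vio23} plays a related role for decision trees. The other
is that a hypothesis carrying little information about a sample cannot overfit
it~\cite{Zha06,XR17}. Transport inequalities were used for the stretch problems of~\cite{BCS16} by
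Boczkowski and Shinkar~\cite{BS19}.

\subsection{Proof Overview}\label{sec:overview}

The sampler outputs a string $x$ and a bit $y_S$ for each progression $S$. Given an input $z$, we would
like to produce a seed on which $x_S=z$, and then read $f(z)$ from $y_S$. The seed must be a projection
of $z$. It must also look like a typical good seed, since the sampler may be wrong elsewhere. Our plan is
to start with a good seed and apply $k$ modifications, one for each coordinate of $S$, each chosen
without looking at the others.

Flipping one seed bit is not enough, since at a typical seed there may be no bit that changes $x_j$. We
therefore write the seed as the sign pattern of a Gaussian vector, and modify it by adding a short real
vector. We call such a random modification a \emph{move}. Since $x$ has nearly full entropy, the
logarithmic Sobolev inequality and transport duality give, for most $j$, a measure-preserving move that
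sets $x_j$ to a random target value.

The main difficulty is interference. The move for $j$ may change another coordinate $x_i$, or change
which move is appropriate for $i$. Neither can be prevented by fixing a few seed bits, because all the
outputs may depend on a common function of the entire seed. Instead, we condition on a random sample of
the things we want to protect. The length of the resulting moves does \emph{not} grow with the size of
the sample. A short move cannot overfit a large sample, so it also protects almost everything outside
the sample. We can then choose the moves one at a time, so that most pairs do not interfere.

Progressions are pairwise independent, so the $k$ moves of a typical progression can be applied
simultaneously. This gives a Gaussian seed that is an affine function of $z$. Finally, we show that two
moves are rarely large in the same coordinate, and use this to round the affine function to a projection.

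\section{Proof of the Main Theorem}\label{sec:proof}

Section~\ref{sec:gauss} passes to Gaussian seeds, and Section~\ref{sec:moves} constructs the moves. The
theorem is proved in Section~\ref{sec:finish}, except for two claims that are proved in
Section~\ref{sec:missing}. Throughout, $K,k,n,f,F,\alpha$ are as in the theorem, and
\[
\eta=K^{-3},\qquad \eps=K^{-20},\qquad B=K^4,\qquad H=B^2/\eps=K^{28},\qquad \delta=K^{-270}.
\]

\subsection{Gaussian Seeds}\label{sec:gauss}

We write $D(\cdot\|\cdot)$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information, with
natural logarithms. Norms are Euclidean unless indicated. Let $\Nor_\tau=N(0,\tau I_r)$ and
$G_\tau=\Nor_{1+\tau}$. In a sum of random vectors, $\Nor_\tau$ stands for a fresh independent sample.
The relative Fisher information is $J(P\|Q)=\Ex_P\|\nabla\ln(dP/dQ)\|^2$. Besides the chain rule, data
processing and Pinsker's inequality, we use the following standard facts~\cite{Gro75,BGL14,Vil09}.

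\begin{description}
\item[Logarithmic Sobolev inequality.] If $P$ has a positive, locally Lipschitz density, then
$D(P\|G_\tau)\le\frac{1+\tau}{2}J(P\|G_\tau)$.
\item[De Bruijn's identity.] If $D(P\|G_\sigma)<\infty$, then for $\tau>0$,
\[
\tfrac{d}{d\tau}D(P*\Nor_\tau\|G_{\sigma+\tau})=-\tfrac12J(P*\Nor_\tau\|G_{\sigma+\tau}).
\]
\item[Donsker--Varadhan inequality.] $\Ex_P[\Lambda]\le D(P\|Q)+\ln\Ex_Q[e^\Lambda]$ for every random
variable $\Lambda$ whose negative part is $P$-integrable.
\item[Kantorovich--Rubinstein duality.] On a complete separable space with a bounded metric, the least
expected distance over couplings of $P$ and $Q$ is attained, and equals $\sup(\Ex_P\phi-\Ex_Q\phi)$ over
$1$-Lipschitz functions $\phi$.
\end{description}

Denote the output bits of $F$ by $x_j$ for $j\in\Z_n$ and $y_S$ for $S\in\Prog$. These are functions of
the seed. Let $P_F$ be the law of $F(U)$, and let $\mu$ be the distribution on seeds proportional to
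\[
2^{-r}\min\bigl\{1,\ \D_{f,n}(F(s))/P_F(F(s))\bigr\}.
\]
The normalizing constant is $1-\TV(P_F,\D_{f,n})\ge\alpha$. Hence $\mu\le2^{-r}/\alpha$, and the image
of $\mu$ under $F$ is at most $\D_{f,n}/\alpha$ pointwise. Draw $s\sim\mu$ and put $X=(x_j(s))_j$.
Writing $U_n$ for the uniform distribution on $n$ bits, we get
\begin{equation}\label{eq:good}
y_S(s)=f(X_S)\ \text{ for all }S,\qquad\text{and}\qquad D(\law(X)\|U_n)\le K .
\end{equation}

Let $\Gamma_0=(s_v|h_v|)_{v\in[r]}$, where $h$ is an independent standard Gaussian vector. Let
$\Gamma_\tau$ be a standard Brownian motion started at $\Gamma_0$, and let $\nu_\tau$ be its law at time
$\tau$. Since $\alpha\ge e^{-K}$,
\begin{equation}\label{eq:dominated}
\nu_\tau\le e^KG_\tau\qquad\text{for all }\tau\ge0 .
\end{equation}
Extend each output bit $g$ to $\R^r$ by $g(\gamma)=g(\sign(\gamma))$. Given $s$, the vector
$\sign(\Gamma_\tau)$ is obtained by flipping each bit of $s$ independently with probability
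$\frac1\pi\arctan\sqrt\tau$. For $\tau\le3\eps$ this is at most $K^{-10}$, so stability gives
\begin{equation}\label{eq:stable}
\Pr[g(\Gamma_\tau)\neq g(s)]\le\eta\qquad\text{for every output bit $g$ and every }\tau\le3\eps .
\end{equation}
From now on we write $Y=\Gamma_\eps$.

\begin{definition}
An \emph{observation} is a random variable $\omega$, jointly distributed with $Y$, such that
$I(\omega;Y)\le H/2$. Its \emph{profile} $\Psi_\omega(\gamma)$ is the conditional law of $\omega$ given
$Y+\Nor_\eps=\gamma$.
\end{definition}

\noindent
For example, each bit $X_i$ is an observation. For $\tau>0$, let $p_\tau(\omega\mid\gamma)$ be the
density of the conditional law of $\omega$ given $Y+\Nor_\tau=\gamma$, with respect to the law of
$\omega$. By Bayes' rule it is the ratio of the densities of $\law(Y\mid\omega)*\Nor_\tau$ and
$\nu_{\eps+\tau}$ at $\gamma$. In particular it is positive and smooth in $\gamma$. The added noise makes
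every profile regular, in the following sense.

\begin{claim}\label{claim:smooth}
We have $J(\nu_\eps\|G_\eps)\le2K/\eps$. Moreover, for every observation $\omega$ and every $u>0$,
\begin{enumerate}
\item $\Ex\|\nabla_\gamma\ln p_\eps(\omega\mid\gamma)\|^2\le8H/\eps$, where $\gamma=Y+\Nor_\eps$;
\item $I(\omega;Y+\Nor_\eps)-I(\omega;Y+\Nor_{\eps+u})\le Hu/\eps$.
\end{enumerate}
\end{claim}

\subsection{The Moves}\label{sec:moves}

\begin{definition}
A \emph{move} is a random triple $(Y,\zeta,b)\in\R^r\times\cube{}\times\R^r$ in which $Y$ and $Y+b$ both
have law $\nu_\eps$, the bit $\zeta$ is uniform and independent of $Y$, and $\|b\|\le B$ always. Put
$\gamma=Y+\Nor_\eps$. The move \emph{sets} the index $j$ if
\[
\Pr[x_j(\gamma+b)\ne\zeta]\le8/K^2 .
\]
Its \emph{disturbance} of an observation $\omega$ is
$\Ex\bigl[\TV(\Psi_\omega(\gamma),\Psi_\omega(\gamma+b))\bigr]$.
\end{definition}

\noindent
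Both $\gamma$ and $\gamma+b$ have law $\nu_{2\eps}$, and $\zeta$ is independent of $\gamma$. The following
claim is the heart of the proof.

\begin{claim}\label{claim:key}
For every observation $\omega$, all but fewer than $n/K^2$ of the indices $j$ are set by some move whose
disturbance of $\omega$ is at most $\delta$.
\end{claim}

\noindent
A move gives rise to an observation of its own, namely its \emph{description} $(\zeta,b+\Nor_\eps)$.
Indeed, $\zeta$ is independent of $Y$, and
\[
I(b+\Nor_\eps;Y\mid\zeta)\le\Ex\|b\|^2/(2\eps)\le H/2 .
\]

We now assign a move to every index, treating the indices one at a time. Let $\omega_i$ denote the
description of the move of an index $i$ that has already been treated. Form a list of $2n$ observations,
consisting of all the bits $X_i$, the descriptions $\omega_i$ defined so far, and constants in the
remaining places. Let $\omega$ consist of an independent uniform position in this list together with the
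observation at that position. Then $\omega$ is an observation, and the disturbance of $\omega$ by any move
is the average of the disturbances of the $2n$ entries. If at least $n/K^2$ indices are untreated,
Claim~\ref{claim:key} provides an untreated index $j$ and a move that sets $j$ and disturbs $\omega$ by
at most $\delta$. We assign this move to $j$ and repeat. When fewer than $n/K^2$ indices are left, we treat
them in any order and give each the trivial move $b=0$.

Write $\dis_j(\cdot)$ for disturbance by the move of $j$. If $i$ was treated before $j$, define the
\emph{interference} of the pair by
\[
e(i,j)=e(j,i)=\dis_j(\omega_i)+\dis_j(X_i)+\dis_i(X_j).
\]
By construction, the sum of $e(i,j)$ over unordered pairs is at most $n\cdot2n\delta$. Therefore
\begin{equation}\label{eq:pairs}
\Ex[e(i,j)]\le8\delta\qquad\text{for a uniform pair of distinct indices }i,j .
\end{equation}

Two more remarks will be needed. First, let $\kappa_j(\gamma,\zeta)$ be the conditional law of $b$ given
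$(\gamma,\zeta)$ in the move of $j$. If we draw $\gamma\sim\nu_{2\eps}$, an independent uniform $\zeta$,
and then $b\sim\kappa_j(\gamma,\zeta)$, we recover the joint law of $(\gamma,\zeta,b)$ in that move. For
fixed $\gamma$, the law of $(\zeta,b+\Nor_\eps)$ in this experiment is $\Psi_{\omega_j}(\gamma)$.

Second, by~\eqref{eq:stable} the expected distance between $\Psi_{X_i}(\gamma)$ and the point mass at
$x_i(\gamma)$ is at most $\eta$ when $\gamma\sim\nu_{2\eps}$. By the triangle inequality, the move of $j$
satisfies
\begin{equation}\label{eq:keep}
\Pr[x_i(\gamma+b)\ne x_i(\gamma)]\le\dis_j(X_i)+2\eta .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:finish}

Let $T$ be a set of $t$ indices. Draw $\gamma^0\sim\nu_{2\eps}$, uniform bits
$\zeta=(\zeta_j)_{j\in T}$, and $\xi\sim\Nor_\eps$, all independently. We apply the moves of $T$ in two
ways.

\paragraph{The sequential process.}
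List $T$ as $j_1,\dots,j_t$ in the \emph{reverse} of the order of treatment. For $l=1,\dots,t$, draw
$b_l\sim\kappa_{j_l}(\gamma^{l-1},\zeta_{j_l})$ and put $\gamma^l=\gamma^{l-1}+b_l$. The result is
$\Gseq=\gamma^t+\xi$. By induction, each $\gamma^l$ has law $\nu_{2\eps}$, and
$(\gamma^{l-1},\zeta_{j_l},b_l)$ is distributed as in the move of $j_l$. In particular
$\Gseq\sim\nu_{3\eps}$.

\paragraph{The parallel process.}
For every index $j$, draw $b_j^+\sim\kappa_j(\gamma^0,+1)$ and $b_j^-\sim\kappa_j(\gamma^0,-1)$, all
independently given $\gamma^0$. For each $j\in T$ add to $\gamma^0$ the vector selected by $\zeta_j$, and
then add $\xi$. The result is
\[
\Gpar=c+\sum_{j\in T}\zeta_ja_j+\xi,\qquad\text{where}\quad
a_j=\frac{b_j^+-b_j^-}{2},\quad c=\gamma^0+\sum_{j\in T}\frac{b_j^++b_j^-}{2}.
\]
Note that $\|a_j\|\le B$, that the law of $a=(a_j)_j$ does not depend on $T$, and that $(c,a)$ is
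independent of $(\zeta,\xi)$.

\begin{claim}\label{claim:hybrid}
The statistical distance between $(\zeta,\Gseq)$ and $(\zeta,\Gpar)$ is at most
$\sum_{\{i,j\}\subseteq T}e(i,j)$.
\end{claim}

\begin{proof}
For $0\le m\le t$, let hybrid $m$ perform the first $m$ moves sequentially and draw each remaining $b_l$
from $\kappa_{j_l}(\gamma^0,\zeta_{j_l})$. It outputs $(\zeta,\gamma^0+\sum_lb_l+\xi)$. Hybrid $0$ is the
parallel process and hybrid $t$ is the sequential one.

In hybrids $m-1$ and $m$, the vector $\gamma^0$ and the pairs $(\zeta_{j_l},b_l)$ with $l\neq m$ have the
same joint law. Given these, the output is a function of $(\zeta_{j_m},b_m+\xi)$. The conditional law of
this pair is $\Psi_{\omega_{j_m}}(\gamma^0)$ in hybrid $m-1$, and $\Psi_{\omega_{j_m}}(\gamma^{m-1})$ in
hybrid $m$. So the two hybrids are at distance at most
\[
\sum_{l<m}\Ex\bigl[\TV(\Psi_{\omega_{j_m}}(\gamma^{l-1}),\Psi_{\omega_{j_m}}(\gamma^{l}))\bigr]
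=\sum_{l<m}\dis_{j_l}(\omega_{j_m})\le\sum_{l<m}e(j_l,j_m).
\]
The last step holds because $j_m$ was treated before $j_l$. Now sum over $m$.
\end{proof}

\noindent
Next we show that different moves are rarely large in the same coordinate. Otherwise, applying many moves
in parallel would push some coordinate of the seed too far.

\begin{claim}\label{claim:collision}
For a uniform pair of distinct indices $i,j$ we have
$\Ex\sum_{v\in[r]}a_{i,v}^2a_{j,v}^2\le116K^{-78}$.
\end{claim}

\begin{proof}
Let $T$ be a uniform set of $t=K^{88}$ indices. By~\eqref{eq:dominated} and $r\le e^K$,
\[
\Pr[\|\Gseq\|_\infty\ge K]\le e^K\cdot2re^{-K^2/4}\le K^{-94}.
\]
By Claim~\ref{claim:hybrid} and~\eqref{eq:pairs}, it follows that
$\Pr[\|\Gpar\|_\infty\ge K]\le K^{-94}+4t^2\delta=5K^{-94}$.

Let $E$ be the event that $\sum_{j\in T}a_{j,v}^2\ge4K^2$ for some $v$. Fix $(T,c,a)$ for which $E$ holds,
fix such a $v$, and put $R=\sum_{j\in T}\zeta_ja_{j,v}$. Since $\Ex R^4\le3(\Ex R^2)^2$, the
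Paley--Zygmund inequality gives $\Pr[|R|\ge K]\ge3/16$. As $R$ is symmetric and independent of $\xi$, we
get $|\Gpar_v|\ge K$ with probability at least $3/32$. Hence $\Pr[E]\le54K^{-94}$.

We always have $\sum_v\sum_{j\in T}a_{j,v}^2\le tB^2$. Therefore
\[
t(t-1)\Ex\sum_va_{i,v}^2a_{j,v}^2\le\Ex\sum_v\Bigl(\sum_{l\in T}a_{l,v}^2\Bigr)^2
\le4K^2\cdot tB^2+54K^{-94}(tB^2)^2 .
\]
Dividing by $t(t-1)\ge t^2/2$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S\in\Prog$ be uniform, and run both processes on the set of its $k$ entries. We view $\zeta$ as an
element of $\cube{k}$, ordered as in $S$. Any two entries of $S$ form a uniform pair of distinct indices,
so~\eqref{eq:pairs} and Claim~\ref{claim:collision} apply to them.

\paragraph{Step 1 (the parallel process computes $f$).}
Consider first the sequential process. We have $x_j(\Gseq)=\zeta_j$ for all $j\in S$, unless one of the
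following happens.
\begin{itemize}
\item Some $j\in S$ is among the indices that were left over. This has probability at most $k/K^2$.
\item The move of some other $j\in S$ misses its target $\zeta_j$. This has probability at most $8k/K^2$.
\item Some $x_j$ is changed by a later move. By~\eqref{eq:keep} and~\eqref{eq:pairs}, this has
probability at most $\binom k2(8\delta+2\eta)$.
\item Some $x_j$ is changed by adding $\xi$. Since $(\gamma^k,\Gseq)$ is distributed as
$(\Gamma_{2\eps},\Gamma_{3\eps})$, by~\eqref{eq:stable} this has probability at most $2k\eta$.
\end{itemize}
Moreover, $\Gseq\sim\nu_{3\eps}$ for every $S$. So by~\eqref{eq:good} and~\eqref{eq:stable}, we have
$y_S(\Gseq)=f(x_S(\Gseq))$ except with probability $(k+1)\eta$. Passing to the parallel process costs at
most $4k^2\delta$, by Claim~\ref{claim:hybrid}. Altogether,
\begin{equation}\label{eq:parallel}
\Pr[y_S(\Gpar)\neq f(\zeta)]\le11/K .
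\end{equation}

\paragraph{Step 2 (rounding to a projection).}
Put $\hat a_j=a_j/\sqrt\eps$, so that $\|\hat a_j\|^2\le H$, and let $\theta=K^{-17}$. Call $v\in[r]$
\emph{large} if $\max_{j\in S}|\hat a_{j,v}|>\theta$, and \emph{small} otherwise. For a large $v$, let
$j(v)$ be the first index attaining the maximum. For a small $v$, choose $j(v)\in S$ uniformly and
independently. Define
\[
\Gproj_v=\begin{cases}
c_v+\zeta_{j(v)}\,a_{j(v),v}+\xi_v & \text{if $v$ is large,}\\
c_v+k\,\zeta_{j(v)}\,a_{j(v),v}+\xi_v & \text{if $v$ is small.}
\end{cases}
\]
Given $(S,c,a,\zeta)$, both $\Gproj$ and $\Gpar$ have independent coordinates. Let $D_v$ be the relative
entropy of the conditional law of $\Gproj_v$ with respect to that of $\Gpar_v$.

If $v$ is large, the two laws are Gaussians of variance $\eps$. Averaging over $\zeta$,
\[
\Ex_\zeta[D_v]=\frac12\sum_{i\in S,\ i\neq j(v)}\hat a_{i,v}^2
\le\frac1{2\theta^2}\sum_{i,j\in S,\ i\ne j}\hat a_{i,v}^2\hat a_{j,v}^2 .
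\]
By Claim~\ref{claim:collision}, the expected total contribution of the large coordinates is at most
$\frac12\theta^{-2}k^2\eps^{-2}\cdot116K^{-78}\le58K^{-2}$.

If $v$ is small, put $w_j=k\zeta_j\hat a_{j,v}-\sum_{i\in S}\zeta_i\hat a_{i,v}$. After shifting and
scaling, we are comparing the uniform mixture of the Gaussians $N(w_j,1)$, $j\in S$, with $N(0,1)$. The
numbers $w_j$ have average $0$, and $|w_j|\le2k\theta\le1$. Relative entropy is at most the
$\chi^2$-divergence, and $e^u\le1+u+u^2$ for $|u|\le1$. So, with $i,j$ independent and uniform in $S$,
\[
D_v\le\Ex_{i,j}[e^{w_iw_j}]-1\le\bigl(\Ex_j[w_j^2]\bigr)^2
\le\Bigl(k\sum_{j\in S}\hat a_{j,v}^2\Bigr)^2\le k^3\theta^2\sum_{j\in S}\hat a_{j,v}^2 .
\]
The small coordinates therefore contribute at most $k^4\theta^2H\le K^{-2}$ in total.

By Pinsker's inequality, $(S,\zeta,\Gproj)$ and $(S,\zeta,\Gpar)$ are at distance at most $6/K$. Together
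with~\eqref{eq:parallel} this gives $\Pr[y_S(\Gproj)\ne f(\zeta)]\le17/K$. The variables $S$, $c$, $a$,
$\xi$ and $(j(v))_v$ are independent of $\zeta$, so we can fix them without increasing this probability.
After that, $\sign(\Gproj_v)$ depends only on the single bit $\zeta_{j(v)}$. Thus
$\pi(\zeta)=\sign(\Gproj)$ is a projection, and the theorem holds with $g=y_S$.
\end{proof}

\subsection{Proof of Missing Claims}\label{sec:missing}

It remains to prove Claim~\ref{claim:smooth} and Claim~\ref{claim:key}.

\begin{proof}[Proof of Claim~\ref{claim:smooth}]
We use the following form of the reverse logarithmic Sobolev inequality, and include its short proof:
\begin{equation}\label{eq:reverse}
J(P*\Nor_\tau\|G_{\sigma+\tau})\le2D(P\|G_\sigma)/\tau .
\end{equation}
Let $P^\gamma$ and $G^\gamma$ be the conditional laws of $V$ given $V+\Nor_\tau=\gamma$, for $V\sim P$ and
for $V\sim G_\sigma$ respectively. Let $m_P$ and $m_G$ be their means. Differentiating the two
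convolutions shows that the gradient of the logarithm of their ratio at $\gamma$ is $(m_P-m_G)/\tau$. The
law $G^\gamma$ is Gaussian with covariance at most $\tau I_r$. So the Donsker--Varadhan inequality, applied
to a linear function, gives $\|m_P-m_G\|^2\le2\tau D(P^\gamma\|G^\gamma)$. By the chain rule, the average of
$D(P^\gamma\|G^\gamma)$ over $\gamma\sim P*\Nor_\tau$ is at most $D(P\|G_\sigma)$. This
proves~\eqref{eq:reverse}.

Taking $P=\nu_0$ and using~\eqref{eq:dominated} gives $J(\nu_\eps\|G_\eps)\le2K/\eps$. Now let
$P_\omega=\law(Y\mid\omega)$. Then
\[
\Ex D(P_\omega\|G_\eps)=I(\omega;Y)+D(\nu_\eps\|G_\eps)\le H/2+K\le H .
\]
We have
\[
\ln p_\eps(\omega\mid\cdot)=\ln\frac{d(P_\omega*\Nor_\eps)}{dG_{2\eps}}-\ln\frac{d\nu_{2\eps}}{dG_{2\eps}} .
\]
By~\eqref{eq:reverse}, the gradient of each term has second moment at most $2H/\eps$. This gives the first
item. For the second, write
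\[
I(\omega;Y+\Nor_\tau)=\Ex D(P_\omega*\Nor_\tau\|G_{\eps+\tau})-D(\nu_{\eps+\tau}\|G_{\eps+\tau}).
\]
The subtracted term does not increase with $\tau$. By de Bruijn's identity and~\eqref{eq:reverse}, the
first term decreases at rate at most $H/\tau$. Integrate over $\eps\le\tau\le\eps+u$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:key}]
Let $M=64HB^2/(\eps\delta^4)=64K^{1136}$. Given $(X,Y)$, draw $M$ independent pairs
$(\xi^l,\omega^l)$, where $\xi^l\sim\Nor_\eps$ and $\omega^l\sim\Psi_\omega(Y+\xi^l)$. Let $Z$ be the
list of these pairs. Each $(\omega^l,Y+\xi^l)$ is distributed as $(\omega,Y+\Nor_\eps)$. We construct
moves that preserve the conditional law of $Y$ given $Z$, and then show that every such move has small
disturbance.

\paragraph{Step 1 (Lipschitz functions do not predict $X$).}
Let $\varphi_j(y,z)$, $j\in\Z_n$, be measurable functions that are bounded by $B$ in absolute value and
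are $2$-Lipschitz in $y$. We show that
\begin{equation}\label{eq:predict}
\sum_j\Ex[X_j\varphi_j(Y,Z)]\le7n .
\end{equation}
Let $W=\varphi(Y,Z)/B+N(0,I_n)$, where $\varphi=(\varphi_j)_j$. The conditional density of $Y$ given
$(Z,W)$, with respect to $G_\eps$, is proportional to
\[
\frac{d\nu_\eps}{dG_\eps}(y)\cdot\prod_{l=1}^Mp_\eps(\omega^l\mid y+\xi^l)\cdot
\exp\bigl(-\tfrac12\|W-\varphi(y,Z)/B\|^2\bigr).
\]
It is positive and locally Lipschitz. Consider the logarithmic gradients of the three factors at $y=Y$.
By Claim~\ref{claim:smooth}, the first two have $L^2$ norms at most $\sqrt{2K/\eps}$ and
$M\sqrt{8H/\eps}$. Their sum is at most $4MK^{24}\le\sqrt n/B$, because $n\ge K^{2400}$. The third gradient
is a combination of the vectors $\nabla\varphi_j/B$ with independent standard Gaussian coefficients, so
its $L^2$ norm is at most $2\sqrt n/B$. The logarithmic Sobolev inequality now gives
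\[
I(Y;Z,W)\le\Ex D(\law(Y\mid Z,W)\|G_\eps)\le9n/B^2 .
\]
The pair $(Z,W)$ depends on $X$ only through $Y$. Hence, by~\eqref{eq:good},
\[
\Ex D(\law(X\mid Z,W)\|U_n)\le9n/B^2+K\le10n/B^2 .
\]
Superadditivity over the coordinates and Pinsker's inequality give
$\Ex\|\Ex[X\mid Z,W]\|^2\le20n/B^2$. Also $\Ex\|W\|^2\le2n$. By the Cauchy--Schwarz inequality,
\[
\frac1B\sum_j\Ex[X_j\varphi_j(Y,Z)]=\Ex\bigl\langle\Ex[X\mid Z,W],W\bigr\rangle\le\sqrt{40}\,n/B ,
\]
which proves~\eqref{eq:predict}.

\paragraph{Step 2 (constructing the moves).}
Give $\R^r\times\cube{}$ the metric in which $(y,\beta)$ and $(y',\beta')$ are at distance
$\min\{\|y-y'\|,B\}$ if $\beta=\beta'$, and at distance $B$ otherwise. Let $C_j(Z)$ be the optimal
transport cost between the conditional laws of $(Y,X_j)$ and $(Y,-X_j)$ given $Z$. If $\phi$ is
$1$-Lipschitz for this metric, then
\[
\phi(Y,X_j)-\phi(Y,-X_j)=X_j\bigl(\phi(Y,1)-\phi(Y,-1)\bigr),
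\]
and the function in parentheses is $2$-Lipschitz and bounded by $B$. So duality and~\eqref{eq:predict}
give $\sum_j\Ex[C_j(Z)]\le7n$.%
\footnote{Nearly optimal functions $\phi$ can be taken from a fixed countable family, and hence can be
chosen measurably in $Z$. Optimal couplings can also be chosen measurably~\cite[Corollary 5.22]{Vil09}.}
Thus $\Ex[C_j(Z)]\le7K^2$ for all but fewer than $n/K^2$ indices. Fix an index $j$ with this property.

An optimal coupling gives pairs $(Y,X_j)$ and $(Y',X'_j)$ with the same conditional law given $Z$. Call it
a \emph{success} if $X'_j=-X_j$ and $\|Y'-Y\|<B$. A failure costs $B$, so it has probability at most
$7K^2/B=7/K^2$. We modify the coupling so that the two pairs are equal on failure. To do so, for each value
of $Z$, restrict the coupling to the successes and average it with its transpose. The resulting measure has
two equal marginals, both at most $\law(Y,X_j\mid Z)$. Place the missing mass on the diagonal. This does
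not change the probability of success.

Let $\zeta$ be an independent uniform bit. If $\zeta=X_j$, put $b=0$ and $X^*=X_j$. Otherwise put $b=Y'-Y$
and $X^*=X'_j$. The choice between the two cases is a fair coin independent of $(Z,Y,X_j,Y',X'_j)$, so
\begin{equation}\label{eq:same}
(Z,Y+b,X^*)\quad\text{has the same law as}\quad(Z,Y,X_j).
\end{equation}
Hence $(Y,\zeta,b)$ is a move. On success we have $X^*=\zeta$. By~\eqref{eq:same} and~\eqref{eq:stable}, we
have $x_j(Y+b+\Nor_\eps)=X^*$ except with probability $\eta$. Since $7/K^2+\eta\le8/K^2$, the move sets
$j$.

\paragraph{Step 3 (the disturbance is small).}
We use only that $\|b\|\le B$ and that $(Z,Y+b)$ has the law of $(Z,Y)$. Let $u=\eps\delta^2/(8H)$, and
write $p=p_\eps$ and $q=p_{\eps+u}$. For $y,\hat y\in\R^r$, define the averaged Hellinger affinity
\[
A(y,\hat y)=\Ex_{\xi\sim\Nor_\eps}\int\sqrt{p(\omega\mid y+\xi)\,q(\omega\mid\hat y+\xi)}\ d\,\law(\omega)
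\ \in(0,1].
\]
Let $P$ be the law of $(Y,Z,\hat Y)$ with $\hat Y=Y+b+\Nor_u$, and let $Q$ be its law with
$\hat Y=Y+\Nor_u$. By convexity of relative entropy, $D(P\|Q)\le B^2/(2u)$. Define
\[
\Lambda=\frac12\sum_{l=1}^M\ln\frac{q(\omega^l\mid\hat Y+\xi^l)}{p(\omega^l\mid Y+\xi^l)}-M\ln A(Y,\hat Y).
\]
Under $Q$, given $(Y,\hat Y)$, the pairs $(\xi^l,\omega^l)$ are independent and have their original
distribution. Hence $\Ex_Q[e^\Lambda]=1$. Under $P$, by~\eqref{eq:same}, the pair
$(\omega^l,\hat Y+\xi^l)$ is distributed as $(\omega,Y+\Nor_{\eps+u})$. So each logarithm in the sum is
integrable, with expectation
\[
I(\omega;Y+\Nor_{\eps+u})-I(\omega;Y+\Nor_\eps)\ge-Hu/\eps
\]
by Claim~\ref{claim:smooth}. The Donsker--Varadhan inequality gives $\Ex_P[\Lambda]\le B^2/(2u)$, and
therefore
\[
\Ex_P[1-A(Y,\hat Y)]\le\Ex_P[-\ln A(Y,\hat Y)]\le\frac{B^2}{2uM}+\frac{Hu}{2\eps}=\frac{\delta^2}{8}.
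\]
Two distributions with affinity $A$ are at statistical distance at most $\sqrt{2(1-A)}$. Let $\Psi'(\gamma)$
be the law with density $q(\cdot\mid\gamma)$, and let $\xi\sim\Nor_\eps$ be fresh. By Jensen's inequality,
\begin{equation}\label{eq:half}
\Ex\bigl[\TV(\Psi_\omega(Y+\xi),\Psi'(\hat Y+\xi))\bigr]\le\delta/2 .
\end{equation}
The same argument applies when $b=0$, and $(Y+b,\hat Y)$ is distributed as $(Y,Y+\Nor_u)$. So
\eqref{eq:half} also holds with $\Psi_\omega(Y+b+\xi)$ in place of $\Psi_\omega(Y+\xi)$. By the triangle
inequality, the disturbance of $\omega$ is at most $\delta$.
\end{proof}

\section{Small-Depth Circuits Are Stable}\label{sec:stable}

\paragraph{Proposition~\ref{prop:stable} (restated).}
{\em Fix $d\ge1$ and let $K$ be sufficiently large. The following functions are $(K,\alpha)$-stable:
\textup{(1)} circuits of depth $d$ and size at most $2^{K^{1/d}}$, for $\alpha\ge2^{-K^{1/d}}$;
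\textup{(2)} decision trees of depth at most $K$, for all $\alpha>0$; \textup{(3)} functions of total
influence at most $K^6$, and functions of at most $\sqrt K$ halfspaces, for $\alpha\ge1/K$.}

\medskip
\noindent
We use the standard consequence of H\aa stad's switching lemma~\cite{Has86,LMN93}. There is an absolute
constant $C$ with the following property. Let $g$ have a circuit of depth $d$ and size $m$, and let
$w\ge1$ be an integer. Keep each variable alive independently with probability $p=(Cw)^{-d}$, and fix the
others uniformly. Then, except with probability $m2^{-w}$, the restricted function has a decision tree of
depth at most $w$.

\begin{proof}
Let $\rho$, $\mu$, $s$ and $s'$ be as in Definition~\ref{def:stable}. Suppose first that $g$ is a decision
tree of depth $K$. Its value can change only if a bit on the path of $s$ is flipped, which has probability
at most $K\rho\le K^{-3}$.

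For a circuit of size $m$, take $w=\lceil3K^{1/d}\rceil$ and $p=(Cw)^{-d}$. Note that $\rho\le p$. Generate
$s'$ by choosing a random set $R$ that contains each variable with probability $p$, and then flipping each
variable of $R$ with probability $\rho/p$. Consider the restriction that fixes the variables outside $R$
according to $s$. Since $\mu\le2^{-r}/\alpha$, the restricted function has a tree of depth at most $w$
except with probability $m2^{-w}/\alpha\le2^{-K^{1/d}}$. Hence
\[
\Pr[g(s)\ne g(s')]\le2^{-K^{1/d}}+w(Cw)^d\rho\le2^{-K^{1/d}}+O_d(K^{-8})\le K^{-3}.
\]

In the last case, the probability under $\mu$ is at most $1/\alpha\le K$ times the probability under the
uniform distribution. The latter is at most $\rho$ times the total influence. For a single halfspace it is
$O(\sqrt\rho)$, by a theorem of Peres~\cite{Per04}, and a union bound handles $\sqrt K$ halfspaces.
\end{proof}

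\section{Every Additional Layer Helps for Sampling}\label{sec:hierarchy}

In this section we prove Corollaries~\ref{cor:hierarchy} and~\ref{cor:trees}. In both, the distribution is
$\D_f$ for a suitable function $f$ on $k$ bits. By Bertrand's postulate, its length is
$N=n^2\le4k^{4800}$.

The first corollary uses the average-case depth hierarchy theorem of Rossman, Servedio and
Tan~\cite[Theorem 1]{RST15}; see also~\cite{HRST17}. For every fixed $d\ge1$ and infinitely many $k$, it
gives an explicit read-once formula $f$ of depth $d+1$ on $k$ variables with the following property. Every
circuit of depth $d$ with at most $2^{k^{1/(6d)}}$ gates agrees with $f$ on at most a
$\frac12+k^{-\Omega(1/d)}$ fraction of the inputs.

\begin{proof}[Proof of Corollary~\ref{cor:hierarchy}]
Let $f$ be this formula. The entries of a progression are distinct, so evaluating $f$ on each progression
samples $\D_f$ exactly by read-once formulas of depth $d+1$. Choose $c>0$ so that $N^{c/d}\le k^{1/(6d)}$.
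Suppose that a circuit of depth $d$ and size $2^{N^{c/d}}$ had output at distance less than
$1-2^{-N^{c/d}}$ from $\D_f$. By Corollary~\ref{cor:circuits}, a circuit of the same depth and size would
agree with $f$ on a $1-20/k$ fraction of the inputs. For large $k$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
Let $k=w2^w$, and let $f$ be the OR of $2^w$ ANDs on disjoint blocks of $w$ variables. Then $\D_f$ is
sampled exactly by read-once DNFs.

We first check that a decision tree of depth $q\le\sqrt k$ disagrees with $f$ with probability at least
$1/e-o(1)$. Let $f'$ be the OR of those terms whose blocks the tree does not query. At every leaf there are
between $2^w-q$ and $2^w$ such terms, so $f'$ is false with conditional probability $1/e+o(1)$. The tree
therefore disagrees with $f'$ with probability at least $1/e-o(1)$. A block is still uniform at the moment
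the tree first queries it, so $\Pr[f\neq f']\le q2^{-w}=o(1)$.

Now suppose that decision trees of depth at most $\sqrt k$ sample $\D_f$ to within distance $1-e^{-k}$.
They read at most $n^22^{\sqrt k}\le e^k$ seed bits in total. By Proposition~\ref{prop:stable},
Theorem~\ref{thm:main} applies with $K=k$ and $\alpha=e^{-k}$. A projection of a decision tree is a decision
tree of no greater depth, so some tree of depth at most $\sqrt k$ disagrees with $f$ with probability at
most $20/k$. This is a contradiction. Finally, choose $c$ so that $N^c\le\sqrt k$.
\end{proof}

\section{Concluding Remarks and Open Problems}

\subsubsection*{Samplers that are not noise stable.}
Stability is used only through~\eqref{eq:stable}, but there it is essential, since we add noise to the seed
three times. A single parity gate can destroy it.

\begin{problem}
Does an analogue of Corollary~\ref{cor:circuits} hold for constant-depth circuits with parity gates, or with
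arbitrary modular gates?
\end{problem}

\subsubsection*{A single hard bit.}
The distribution $\D_f$ appends many bits to $x$. The questions of~\cite{Vio12,LV12} that
motivated~\cite{BCS16} concern a single appended bit, and our argument does not cover that case.

\begin{problem}
For every $d$, is there a function $b$ in $\AC$ such that sampling $(x,b(x))$ in depth $d$ requires
exponential size?
\end{problem}

\subsubsection*{The length of the distribution.}
The polynomial relating $n$ to $k$ has a very large degree, and this determines the constant $c$ in
Corollaries~\ref{cor:hierarchy} and~\ref{cor:trees}. A much more economical lifting could give nearly tight
bounds in terms of the output length.

\begin{problem}
Is there a distribution on $N$ bits that is sampled by polynomial-size DNFs and requires decision trees of
depth $N^{1-o(1)}$?
\end{problem}

\end{document}
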